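\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Cy}{\mathcal{C}}
\DeclareMathOperator*{\osc}{osc}

\title[Aronsson equations and the $C^{p'}$-conjecture]{$C^{1,\alpha}$-regularity for Aronsson equations and the anisotropic $C^{p'}$-conjecture at large exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an improvement of flatness for degenerate elliptic equations that diffuse, up to a small error, in a single direction determined by the gradient. It follows that Lipschitz solutions of Aronsson's equation are of class $C^{1,\alpha}$ in every dimension, for every $C^2$ Hamiltonian $H(x,u,P)$ with $D_P^2H>0$, and with $\alpha$ depending only on the dimension. For any smooth uniformly convex norm, we also obtain $C^{1,\alpha}$-estimates for the associated $p$-Laplacian that are uniform as $p\to\infty$. These yield the optimal $C^{p'}$-regularity for its Poisson equation when $p$ is large.
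\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of the gradient for the degenerate equation
\begin{equation}\label{poisson}
-\Delta_{N,p}u:=-\operatorname{div}\big(N(Du)^{p-1}DN(Du)\big)=f\in L^\infty(B_1),\qquad p>2,
\end{equation}
and for its counterparts at $p=\infty$. Here $N$ is a norm on $\R^n$, $n\ge 2$, which is smooth away from the origin and such that $N^2$ is uniformly convex. If $N^\circ$ is the dual norm and $p'=p/(p-1)$, then $\Delta_{N,p}(N^\circ)^{p'}$ is constant. Solutions are therefore no better than $C^{p'}=C^{1,\frac1{p-1}}$ in general.

The $C^{p'}$-regularity conjecture asserts that this regularity always holds for the Euclidean norm. Ara\'ujo, Teixeira and Urbano proved it in the plane \cite{ATU}, and reduced it in any dimension to an estimate for $p$-harmonic functions \cite{ATU2}. For $n\geq3$ it was recently established for $p$ near $2$ \cite{LL}, for large $p$ \cite{MWZ}, and under axial symmetry \cite{Oh}.

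At $p=\infty$ the corresponding objects are the absolute minimizers of $\sup H(x,u,Du)$. For $H\in C^2$ they are viscosity solutions \cite{Cr} of Aronsson's equation
\begin{equation}\label{aronsson}
D^2u[D_PH]+D_PH\cdot\big(D_xH+H_u\,Du\big)=0,
\end{equation}
where $X[\xi]:=X\xi\cdot\xi$. Even the continuity of the gradient is a delicate matter here.

\bigskip
\noindent{\bf Problem.} {\it Are Lipschitz solutions of \eqref{aronsson} of class $C^1$ when $D^2_PH>0$?}
\bigskip

In the plane, the answer is positive for $H=|P|^2$, by Savin \cite{S1} and Evans and Savin \cite{ES}, and for $H=H(P)$, by Wang and Yu \cite{WY}; see also \cite{FWZ}. In higher dimensions, Evans and Smart \cite{ESm} proved that infinity harmonic functions are everywhere differentiable, and this was extended to other Hamiltonians in \cite{SWZ,FMZ}. A recent preprint of OpenAI \cite{OA} proves $C^{1,\alpha}$-regularity for $H=|P|^2$ in all dimensions. As far as we know, the problem has remained open for general Hamiltonians when $n\ge3$. Our main result solves it, and allows a bounded source.

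\begin{theorem}\label{main}
Let $\Omega\subset\R^n$ be open and $0<\beta\le1$. Let $H(x,P)$ be of class $C^2$ in $P$, with $D_P^2H$ continuous and positive definite on $\Omega\times\R^n$. Assume that $D_PH$ is locally $\beta$-H\"older in $x$, locally uniformly in $P$. If $u$ is locally Lipschitz and satisfies
\begin{equation}\label{ineq}
-M\le D^2u\big[D_PH(x,Du)\big]\le M\quad\text{in }\Omega
\end{equation}
in the viscosity sense, then $u\in C^{1,\alpha}_{\rm loc}(\Omega)$, where $\alpha>0$ depends only on $n$ and $\beta$.
\end{theorem}

If $u$ is a Lipschitz solution of \eqref{aronsson}, with $H\in C^2$ and $D_P^2H>0$, the lower order terms are locally bounded. Theorem \ref{main} then applies to $H(x,u(x),P)$ with $\beta=1$, so the exponent does not depend on the Hamiltonian. This covers, for instance, infinity harmonic functions on Riemannian manifolds.

The method is stable enough to treat large finite $p$. Call $u$ {\it $(N,p)$-harmonic} if $\Delta_{N,p}u=0$ weakly or, for $p=\infty$, if $u$ is an absolute minimizer of $\sup N(Du)$.

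\begin{theorem}\label{uniform}
There are $p_0$, $\alpha_0>0$ and $C$, depending only on $N$, such that every $(N,p)$-harmonic function in $B_1$, with $p_0\le p\le\infty$, satisfies
$$\|u\|_{C^{1,\alpha_0}(B_{1/2})}\le C\|u\|_{L^\infty(B_1)}.$$
\end{theorem}

\begin{theorem}\label{conj}
Let $\max\{p_0,1+1/\alpha_0\}<p<\infty$. Every bounded weak solution of \eqref{poisson} belongs to $C^{p'}(B_{1/2})$, and
$$\|u\|_{C^{p'}(B_{1/2})}\le C_{N,p}\Big(\|f\|_{L^\infty(B_1)}^{\frac1{p-1}}+\|u\|_{L^\infty(B_1)}\Big).$$
\end{theorem}

For the Euclidean norm, Theorem \ref{conj} is due to Ma, Wang and Zhu \cite{MWZ}. We do not settle the $C^{p'}$-conjecture for intermediate values of $p$, and the constants $\alpha$, $\alpha_0$, $p_0$ are not explicit.

We rely on the Liouville theorem of \cite{OA} for a limiting equation found by Evans and Savin \cite{ES}. To apply it, one must know that a solution is flat at all scales, the small ones included. In \cite{OA} this comes from a three-point estimate for the infinity Laplacian, whose proof uses that the direction of diffusion is a {\it linear} function of the gradient. That structure is lost for a general $H$, but it reappears in the limiting equation. We therefore proceed in the opposite order. We first prove an interior estimate for arbitrary bounded solutions of the limiting equation. We then transfer it, one scale at a time, in the spirit of Savin's small perturbation theory \cite{S2}. The transfer rests on a compactness result for solutions that are flat at one scale only.

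Several devices are borrowed. The notion of a good parameter, the addition of a linear variable and the choice of directions in the three-point argument are from \cite{OA}. A barrier convex along the axis, and doubling of variables at flatness $1/p$, are used in the Euclidean setting in \cite{MWZ}.

The paper is organized as follows. Section \ref{s2} collects the results we quote. Compactness is proved in Section \ref{s3}, and the limiting equation is studied in Section \ref{s4}. Section \ref{s5} contains the improvement of flatness and the proof of Theorem \ref{main}. Finite exponents are treated in Section \ref{s6}.

\section{Rigidity and linear approximation}\label{s2}

Let $d=n-1$, write $z=(x,t)\in\R^d\times\R$, and set $Q=\{|x|<1,\ |t|<1\}$. The limiting equation, understood in the viscosity sense, is
\begin{equation}\label{limit}
\F[v]:=D^2v\big[(D_xv,1)\big]=0.
\end{equation}
We say that $\lambda>0$ is {\it good} for $v$ at $(z,r)$ if there is a {\it fit} $(\xi,a)\in\R^d\times\R$ such that
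$$|v(z+(h,\ell))-v(z)-\xi\cdot h-a\ell|\le\lambda r\quad\text{whenever }|\ell|\le r,\ |h-\ell\xi|\le\sqrt\lambda\, r,$$
all these points lying in the domain of $v$. For any $z,r,\lambda,\xi,a$, the function
\begin{equation}\label{sym}
w(x,t)=\frac{v(z+(h,\ell))-v(z)-\xi\cdot h-a\ell}{\lambda r},\qquad (h,\ell)=r\,(t\xi+\sqrt\lambda\,x,\ t),
\end{equation}
solves \eqref{limit} when $v$ does. Moreover, $\lambda'$ is good for $w$ at $(z',R)$ if and only if $\lambda\lambda'$ is good for $v$ at the corresponding point, with radius $rR$. In particular, \eqref{limit} is invariant under $v\mapsto A^{-1}v(\sqrt{AS}\,x,St)$ for $A,S>0$.

The first result we quote is the Liouville Theorem of \cite[Section 3]{OA}, with $C_0=1$.

\begin{proposition}\label{OA}
Let $v$ be a continuous solution of \eqref{limit} in $\R^d\times\R$. If $1$ is good for $v$ at every $(z,r)$, then $v$ is affine.
\end{proposition}

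The second is the linear approximation property, which goes back to Crandall and Evans; see \cite{WY} and \cite[Theorem 1.1]{FWZ}.

\begin{proposition}\label{linear}
Let $H=H(P)$ be strictly convex and coercive, and let $u$ be an absolute minimizer of $\sup H(Du)$ near $0$. There are $r_j\to0$ and $P$ such that $(u(r_jZ)-u(0))/r_j\to P\cdot Z$ locally uniformly.
\end{proposition}

If $H$ is also $C^2$, viscosity solutions of $D^2u[DH(Du)]=0$ are absolute minimizers \cite{GWY}. For $H=N^2/2$, absolute minimizers are characterized by comparison with the cones $a+bN^\circ(\cdot-y)$, and they solve this equation \cite{ACJ}.

The third is a special case of the main theorem of \cite{S2}.

\begin{proposition}\label{savin}
Let $A$ be a continuous map from $\R^n$ to the nonnegative symmetric matrices, with $A\ge K^{-1}I$ in $B_1$ and $\|A\|_{C^2(B_1)}\le K$. There is $c=c(n,K)>0$ such that every viscosity solution of $A(Dw):D^2w=0$ in $B_1$ with $|w|\le c$ satisfies $\|w\|_{C^2(B_{1/2})}\le1$.
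\end{proposition}

\section{Compactness of flat solutions}\label{s3}

We start with a criterion showing that a one-sided bound is enough for compactness.

\begin{lemma}\label{criterion}
Let $v_k$ be continuous and uniformly bounded in an open subset of $\R^d\times\R$. Assume the following.
\begin{enumerate}
\item[(i)] Every point has a neighborhood in which, for some $C$ and for all small $|h|$ and $\ell>0$,
$$v_k(x+h,t+\ell)\le v_k(x,t)+C\big(|h|^2/\ell+\sqrt\ell\,\big)+o(1),$$
uniformly as $k\to\infty$.
\item[(ii)] There is $K$ such that the lower half-relaxed limit of any subsequence satisfies $\F[\phi]\le K(1+\|D_x^2\phi\|)$ at every point where it is touched from below by a smooth function $\phi$.
\end{enumerate}
Then a subsequence of $v_k$ converges locally uniformly.
\end{lemma}

\begin{proof}
It suffices to prove asymptotic equicontinuity. If it fails, then after a translation and along a subsequence there are $z_k,z_k'\to0$ with $v_k(z_k)\to a$ and $v_k(z_k')\le a-J$, for some $J>0$. Let $\underline v$ be the lower half-relaxed limit of this subsequence, and let $m=\underline v(0)\le a-J$. By (i), there is $\varrho>0$ such that, for all small $\ell$,
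$$\underline v(x,-\ell)\ge a-C(\varrho^2+\sqrt\ell)\ge m+J/2\qquad\text{if }|x|\le\varrho\sqrt\ell.$$
By lower semicontinuity, $\underline v\ge m-\kappa_\ell$ on $D=\{|x|\le\varrho\sqrt\ell,\ |t|\le\ell\}$, where $0\le\kappa_\ell\to0$ as $\ell\to0$. Fix $\eta=\min\{J/8,\varrho^2/23\}$ and let
$$\phi=m-\kappa_\ell+\eta\Big[\Big(1-\frac t\ell\Big)^2-\frac{4|x|^2}{\varrho^2\ell}\Big].$$
Then $\phi\le\underline v$ on $\partial D$. In $D$ we have
$$\F[\phi]\ge\frac{\eta}{\ell^2}\Big(2-\frac{512\,\eta^2}{\varrho^4}\Big)\ge\frac\eta{\ell^2},\qquad \|D_x^2\phi\|=O(1/\ell).$$
For small $\ell$, (ii) thus forces $\phi\le\underline v$ in $D$. At the origin this reads $\eta\le\kappa_\ell$, which is false for small $\ell$.
\end{proof}

\begin{corollary}\label{compactlimit}
A locally bounded family of continuous solutions of \eqref{limit} is locally equicontinuous.
\end{corollary}

\begin{proof}
Condition (ii) follows from the stability of viscosity supersolutions. For (i), suppose $|v|\le M$ and let $\phi(h,\ell)=|h|^2/(2\ell)+K\sqrt\ell$ on $\{|h|\le\sigma,\ 0<\ell\le\sigma\}$. Then $\F[\phi]=-\frac K4\ell^{-3/2}<0$. If $K=K(\sigma,M)$ is large, $\phi\ge2M$ where $|h|=\sigma$ or $\ell=\sigma$. The upper limit of $v(z+\cdot)-v(z)-\phi$ as $\ell\to0$ is nonpositive, and this function has no interior maximum. Hence it is nonpositive.
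\end{proof}

We now describe the class of equations to be perturbed. Fix $\Lambda\ge2$ and a modulus of continuity $\omega$. A constant is called {\it universal} if it depends only on $n$, $\Lambda$ and $\omega$. Let $\mathscr H$ be the set of $H\in C^{1,1}(\R^n)$ such that
$$\Lambda^{-1}I\le D^2H\le\Lambda I,\qquad |DH(0)|\le\Lambda,$$
$H$ is $C^2$ where $DH\ne0$, and $D^2H$ has modulus $\omega$ on $\{|DH|\ge(2\Lambda)^{-1}\}$. A slope $P$ is {\it admissible} if $\Lambda^{-1}\le|DH(P)|\le\Lambda$.

A continuous function $u$ in $B_{2\Lambda}$ is a {\it $\delta$-solution} for $H$ if
\begin{equation}\label{lip}
|u(Z)-u(Z')|\le\Lambda|Z-Z'|+\delta^2
\end{equation}
and, in the viscosity sense,
\begin{equation}\label{delta}
\big|D^2u[DH(Du)]\big|\le\delta\,(1+|Du|^2)(1+\|D^2u\|).
\end{equation}
This means that upper tests satisfy the lower bound in \eqref{delta}, and lower tests the upper bound.

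Given $P$, put $b=DH(P)\neq0$ and $G=D^2H(P)$. Choose a linear map $T:\R^d\to\R^n$ with $T^{\mathsf T}G^{-1}T=I$ and $T^{\mathsf T}G^{-1}b=0$, so that
\begin{equation}\label{G}
G=TT^{\mathsf T}+\frac{b\otimes b}{G^{-1}[b]}.
\end{equation}
For $0<\lambda<1$, consider the thin cylinder
$$\Cy(P,\lambda)=\{tb+\sqrt\lambda\,Tx:\ (x,t)\in\overline Q\},$$
which does not depend on the choice of $T$. We say that $u$ is {\it $(P,\lambda)$-flat} if $|u(Z)-u(0)-P\cdot Z|\le\lambda$ on $\Cy(P,\lambda)$. Its {\it profile} is then
$$v(x,t)=\frac{u(Z)-u(0)-P\cdot Z}{\lambda},\qquad Z=tb+\sqrt\lambda\,Tx,$$
and $|v|\le1$ in $Q$. For $(\xi,a)\in\R^d\times\R$, let $P(\xi,a)$ be the slope defined by
$$T^{\mathsf T}(P(\xi,a)-P)=\sqrt\lambda\,\xi,\qquad b\cdot(P(\xi,a)-P)=\lambda a.$$
It is the slope of the affine function whose profile is $\xi\cdot x+at$. By \eqref{G}, as $\lambda\to0$,
\begin{equation}\label{velocity}
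DH(P(\xi,a))=b+\sqrt\lambda\,T\xi+o(\sqrt\lambda),
\end{equation}
uniformly for $H\in\mathscr H$, admissible $P$ and bounded $(\xi,a)$.

\begin{lemma}\label{compact}
Let $u_k$ be $\delta_k$-solutions for $H_k\in\mathscr H$. Assume $u_k$ is $(P_k,\lambda_k)$-flat, with $P_k$ admissible, $\lambda_k\to0$ and $\delta_k\le K_0\lambda_k$. Then a subsequence of the profiles $v_k$ converges locally uniformly in $Q$. If $\delta_k/\lambda_k\to0$, the limit solves \eqref{limit}.
\end{lemma}

\begin{proof}
We drop the index $k$. A test function $\phi$ for $v$ gives a test function $\Phi$ for $u$, with $D\Phi=P(D_x\phi,\phi_t)$. By \eqref{velocity},
$$D^2\Phi[DH(D\Phi)]=\lambda\big(\F[\phi]+o(1)\big),\qquad \|D^2\Phi\|\le C\|D_x^2\phi\|+o(1).$$
Dividing \eqref{delta} by $\lambda$, we obtain condition (ii) of Lemma \ref{criterion}, and also the last assertion.

It remains to check (i). Let $\mathcal D=\sigma\Cy(P,\lambda)$, with $\sigma>0$ fixed, and let $Z_0+\mathcal D\subset\Cy(P,\lambda)$. For a large constant $K$, put $\eta=K\lambda$ and
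$$\Gamma(Z)=\max\{P'\cdot Z:\ H(P')\le H(P)+\eta\},\qquad \psi(Z)=\Gamma(Z)+\eta|Z|\log\frac{2\Lambda}{|Z|}.$$
We claim that, for small $\lambda$,
\begin{equation}\label{cone}
u(Z_0+Z)-u(Z_0)\le\psi(Z)+C\lambda^2\qquad\text{in }\mathcal D.
\end{equation}
For $|Z|\le\lambda^2$ this follows from \eqref{lip}, since $\psi(Z)\ge P\cdot Z$.

Let $Z=\ell b+\sqrt\lambda\,Th\in\partial\mathcal D$, and take $P'=P(2\sigma^{-2}h,2\sigma^{-2}\ell)$. If $K$ is large, depending on $\sigma$, then $H(P')\le H(P)+\eta$. Hence $\Gamma(Z)\ge P'\cdot Z\ge P\cdot Z+2\lambda$, and flatness gives \eqref{cone} on $\partial\mathcal D$.

In the remaining region, $\psi$ cannot be an upper test. Indeed, the level set $\{H=H(P)+\eta\}$ is a $C^2$ hypersurface on which the curvatures and $|DH|$ lie between positive universal constants. Thus $\Gamma$ is $C^2$ away from the origin and
$$\|D^2\Gamma\|\le C/|Z|,\qquad D^2\Gamma\,Z=0,\qquad DH(D\Gamma)=\kappa Z/|Z|,\quad c\le\kappa\le C.$$
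For $|Z|\ge\lambda^2$ we get $DH(D\psi)=\kappa Z/|Z|+O(\eta|\log\lambda|)$. The second radial derivative of $|Z|\log(2\Lambda/|Z|)$ is $-1/|Z|$, and its Hessian is $O(|\log\lambda|/|Z|)$. Therefore, for small $\lambda$,
$$D^2\psi[DH(D\psi)]\le\frac{-c\eta+C\eta^2|\log\lambda|^2}{|Z|}\le-\frac{c\eta}{2|Z|}.$$
The right-hand side of \eqref{delta}, evaluated on $\psi$, is at most $CK_0\lambda/|Z|$. Taking $K$ large with respect to $K_0$ proves \eqref{cone}.

Finally, let $Z=\ell b+\sqrt\lambda\,Th$ with $\ell>0$, and let $H(P')\le H(P)+\eta$. Uniform convexity gives $b\cdot(P'-P)\le\eta-|P'-P|^2/(2\Lambda)$, and so
$$(P'-P)\cdot Z\le\lambda\big(K\ell+C|h|^2/\ell\big).$$
The logarithmic term in $\psi$ is at most $C\eta|Z|^{1/2}$. Hence \eqref{cone} yields
$$v(x+h,t+\ell)-v(x,t)\le C\big(|h|^2/\ell+\sqrt\ell+\lambda^{1/4}\big),$$
which is (i).
\end{proof}

\section{Analysis of the limiting equation}\label{s4}

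Let $\mathcal V$ be the set of continuous solutions of \eqref{limit} in $Q$ with $|v|\le1$. We first show that its elements are almost Lipschitz, and then use Proposition \ref{OA} to go beyond that threshold.

\begin{lemma}\label{sublinear}
Let $v$ solve \eqref{limit} in $\R^d\times\R$, with $|v(z)-v(z')|\le C(1+|z-z'|^\gamma)$ for all $z,z'$ and some $\gamma<1$. Then $v$ is constant.
\end{lemma}

\begin{proof}
By Corollary \ref{compactlimit}, $v$ is uniformly continuous. Fix $\gamma'\in(\gamma,1)$ and $\kappa>0$. For $z_i=(x_i,t_i)$, write $y=x_1-x_2$ and $h=x_1+x_2-2x_3$, and set
$$\varphi=\kappa|y|^{\gamma'}+\frac{|h|^2+(t_1-t_3)^2+(t_2-t_3)^2}{\eta},\qquad \Psi=v(z_1)+v(z_2)-2v(z_3)-\varphi.$$
Suppose $\Psi=s>0$ at some triple with $h=0$ and $t_1=t_2=t_3$. Then $\sup\Psi\ge s$ for every $\eta\in(0,1)$.

By the growth assumption, the differences $z_i-z_3$ are bounded on $\{\Psi>0\}$, independently of $\eta$. Replacing $v$ by a limit of its translates, we may assume that the supremum is attained. At the maximum, $h$ and $t_i-t_3$ are $O(\sqrt\eta)$. Uniform continuity then shows that $y\ne0$ when $\eta$ is small.

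By the theorem of sums \cite[Theorem 3.2]{CIL}, for each $\epsilon>0$ there are limiting superjets of $v$, $v$ and $-2v$ at these points, whose matrices satisfy $\operatorname{diag}(X_1,X_2,X_3)\le D^2\varphi+\epsilon(D^2\varphi)^2$. The corresponding values of $D_xv$ are
$$\xi_{1}=\frac{2h}\eta+\kappa\gamma'|y|^{\gamma'-2}y,\qquad \xi_{2}=\frac{2h}\eta-\kappa\gamma'|y|^{\gamma'-2}y,\qquad \xi_3=\frac{2h}\eta,$$
and the equation gives $X_i[(\xi_i,1)]\ge0$ for $i=1,2,3$. Letting $\epsilon\to0$, we find that $\varphi$ has a nonnegative second derivative in the direction $((\xi_1,1),(\xi_2,1),(\xi_3,1))$. Along this direction $h$ and $t_i-t_3$ are constant, while $y$ moves radially with nonzero speed. Since $\gamma'<1$, the second derivative is negative, a contradiction.

As $\kappa$ is arbitrary, $v(\cdot,t)$ is concave for each $t$. Its growth is sublinear, so it is constant. The equation now says that $v$ is affine in $t$, and hence constant.
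\end{proof}

\begin{lemma}\label{holder}
For each $\mu\in(0,1)$ there is $C=C(n,\mu)$ such that $|v(z)-v(0)|\le C|z|^\mu$ for all $v\in\mathcal V$ and $z\in Q$.
\end{lemma}

\begin{proof}
Let $E_r=\{|t|\le r,\ |x|\le r^{(1+\mu)/2}\}$. The equation is invariant under $v\mapsto r^{-\mu}v(r^{(1+\mu)/2}x,rt)$. We claim there is a dyadic $M$ with the following property: if a solution satisfies
$$\osc_{z+E_R}v\le R^\mu\quad\text{for all $z\in E_M$ and all dyadic $R\in[1,M]$},$$
then $\osc_{E_{1/2}}v\le2^{-\mu}$. Otherwise, Corollary \ref{compactlimit} produces a nonconstant entire solution satisfying these bounds for all $z$ and all dyadic $R\ge1$. This contradicts Lemma \ref{sublinear}, with $\gamma=2\mu/(1+\mu)$.

The sides of $E_{2^{-j}M}$ are summable in $j$. So there are bounded sets $D_j\ni0$ with $D_{j+1}+E_{2^{-j}M}\subset D_j$ for $j\ge0$. Given $v\in\mathcal V$, let $\tilde v=\frac12v(\sqrt{2s}\,x,st)$, with $s=s(n,\mu)$ so small that $\tilde v$ is defined near $D_0+E_M$. The oscillation of $\tilde v$ is at most $1$. By the claim and induction on $j$,
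$$\osc_{z+E_r}\tilde v\le r^\mu\quad\text{for $z\in D_j$ and dyadic $r\in[2^{-j},M]$}.$$
Taking $z=0$ gives the result.
\end{proof}

\begin{proposition}\label{improvelimit}
There are arbitrarily small $r>0$ such that $1/6$ is good at $(0,r)$ for every $v\in\mathcal V$.
\end{proposition}

\begin{proof}
Suppose not. For all small $r$ we may then define
$$m(r)=\sup\big\{\lambda\in[1/6,r^{-1/2}]:\ \lambda\text{ is not good at $(0,r)$ for some }v\in\mathcal V\big\}\ge1/6.$$
Let $0<\theta<1/2$. By Lemma \ref{holder}, with $\mu$ close to $1$, every $\lambda\in[r^{-\theta},r^{-1/2}]$ is good with the fit $(0,0)$ when $r$ is small. Hence
\begin{equation}\label{subpoly}
m(r)\le C_\theta\, r^{-\theta}\qquad\text{for every }\theta>0.
\end{equation}

\smallskip\noindent{\it Step 1. Choice of scales.} For each integer $k\ge2$ there are arbitrarily small $r_k$ such that
\begin{equation}\label{window}
m(r)\le2m(r_k)\qquad\text{for }r_k/k\le r\le kr_k.
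\end{equation}
Otherwise, for some $r_0$, each $r\le r_0$ admits $r'\in[r/k,kr]$ with $m(r')>2m(r)$. Start at $k^{-j}r_0$ and take $j$ such steps. We reach $r'\in[k^{-2j}r_0,r_0]$ with $m(r')\ge2^j/6$. If $k^{2\theta}<2$, this contradicts \eqref{subpoly} for large $j$.

Choose $r_k\le k^{-100}$ satisfying \eqref{window} and $m(r_k)\le r_k^{-1/100}$. Pick $v_k\in\mathcal V$ and $\lambda_k\in(m(r_k)/2,m(r_k)]$, with $\lambda_k\ge1/6$, such that $\lambda_k$ is not good for $v_k$ at $(0,r_k)$.

If $z\in\frac12Q$, the function $v_k(z+(x/2,t/4))$ belongs to $\mathcal V$. By \eqref{window}, for large $k$ the parameter $4\lambda_k$ is good for it at $(0,r)$ whenever $r_k/k\le r\le kr_k$. In terms of $v_k$, this says that
\begin{equation}\label{allgood}
16\lambda_k\text{ is good at }(z,r)\quad\text{for }z\in\tfrac12Q,\quad \frac{r_k}{4k}\le r\le\frac{kr_k}4.
\end{equation}

\smallskip\noindent{\it Step 2. Blow-up.} Let $(\xi_k,a_k)$ be a fit for the parameter $16\lambda_k$ at $(0,r_k)$, and define $w_k$ by \eqref{sym} with these data. Evaluating the fit on $\{\ell=0\}$ and using Lemma \ref{holder}, we get $|\xi_k|\le Cr_k^{-1/2}$. So the change of variables in \eqref{sym} sends any fixed compact set into $\frac12Q$, for large $k$. By \eqref{allgood}, for every fixed $(z,R)$ and large $k$, the parameter $1$ is good for $w_k$ at $(z,R)$. Also, $w_k(0)=0$ and $|w_k|\le1$ on $\overline Q$.

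We check that $w_k$ is locally bounded. Let $(\xi^j,a^j)$ be a fit for $w_k$ at $(0,2^j)$, with $(\xi^0,a^0)=0$. Comparing consecutive fits on $\{\ell=0\}$ gives $|\xi^{j+1}-\xi^j|\le3$, so $|\xi^j|\le3j$. The $j$-th fit is therefore valid on
$$\{|x|\le2^{j-1},\ |t|\le2^j/(6j)\},\qquad j\ge1.$$
Evaluating it at $(0,1/6)$ bounds $a^j$ independently of $k$. These boxes exhaust the space, which gives the local bound.

By Corollary \ref{compactlimit}, a subsequence of $w_k$ converges locally uniformly to an entire solution $w$. For fixed $(z,R)$ the fits of $w_k$ are bounded, as one sees by evaluating them first on $\{\ell=0\}$ and then at $(R\xi,R)$. They pass to the limit, and Proposition \ref{OA} shows that $w$ is affine. But then $1/16$ is good for $w_k$ at $(0,1)$ when $k$ is large. This means that $\lambda_k$ is good for $v_k$ at $(0,r_k)$, contrary to its choice.
\end{proof}

\section{Analysis on the set of non-degenerate points}\label{s5}

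Given $\beta\in(0,1]$, fix $\rho=\rho(n,\beta)\le2^{-1/\beta}$ such that Proposition \ref{improvelimit} holds with $r=2\rho$. For a function $u$, write $u^r(Z)=(u(rZ)-u(0))/r$. The next statement is the key estimate of the paper.

\begin{proposition}\label{improve}
There are $\lambda_0,\epsilon_0,C>0$, depending only on $n$, $\Lambda$, $\omega$ and $\rho$, with the following property. Let $u$ be an $\epsilon_0\lambda$-solution for $H\in\mathscr H$, which is $(P,\lambda)$-flat with $P$ admissible and $\lambda\le\lambda_0$. Then $u^\rho$ is $(P',\lambda/2)$-flat for some $P'$ with $|P'-P|\le C\sqrt\lambda$.
\end{proposition}

\begin{proof}
Consider a sequence of $\delta_k$-solutions as in Lemma \ref{compact}, with $\delta_k/\lambda_k\to0$. It suffices to prove the conclusion along a subsequence, with a constant $C$ that does not depend on the sequence. The profiles converge to some $v\in\mathcal V$ with $v(0)=0$. By the choice of $\rho$, there is $(\xi,a)$ such that
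$$|v(x,t)-\xi\cdot x-at|\le\frac\rho3\qquad\text{if }|t|\le2\rho,\ |x-t\xi|\le\frac{2\rho}{\sqrt6}.$$
Since $|v|\le1$, the pair $(\xi,a)$ is bounded in terms of $\rho$. Let $P_k'=P_k(\xi,a)$, so that $|P'_k-P_k|\le C\sqrt{\lambda_k}$.

The maps $T$ associated with $P_k$ and $P_k'$ can be chosen to differ by $o(1)$. By \eqref{velocity}, in the coordinates $(x,t)$ the cylinders $\rho\,\Cy(P_k',\lambda_k/2)$ converge to
$$\{|t|\le\rho,\ |x-t\xi|\le\rho/\sqrt2\},$$
which lies in the interior of the box above. On these cylinders we thus have $|u_k(Z)-u_k(0)-P_k'\cdot Z|\le\lambda_k(\rho/3+o(1))\le\rho\lambda_k/2$ for large $k$.
\end{proof}

We iterate this estimate. Put $\lambda_j=2^{-j}\lambda_0$. Let $u$ be $(P_0,\lambda_0)$-flat, with $2\Lambda^{-1}\le|DH(P_0)|\le\Lambda/2$, and suppose that
\begin{equation}\label{hyp}
u^{\rho^j}\text{ is an $\epsilon_0\lambda_j$-solution for }0\le j<J,\qquad\text{where }J\le\infty.
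\end{equation}
After decreasing $\lambda_0$, Proposition \ref{improve} gives admissible slopes $P_j$, for $j\le J$, such that $u^{\rho^j}$ is $(P_j,\lambda_j)$-flat and $|P_{j+1}-P_j|\le C\sqrt{\lambda_j}$.

The cylinder $\rho^j\Cy(P_j,\lambda_j)$ contains the ball of radius $s_j=c\sqrt{\lambda_j}\,\rho^j$. Define $\alpha=\alpha(n,\beta)$ by $(\rho/\sqrt2)^\alpha=1/\sqrt2$, so that $\sqrt{\lambda_j}$ is comparable to $s_j^\alpha$. If $|P_*-P_j|\le C\sqrt{\lambda_j}$ for all $j\le J$, then $|u(Z)-u(0)-P_*\cdot Z|\le C\sqrt{\lambda_j}\,s_j$ on $B_{s_j}$. Hence
\begin{equation}\label{decay}
|u(Z)-u(0)-P_*\cdot Z|\le C|Z|^{1+\alpha}\qquad\text{for }s_J\le|Z|\le s_0.
\end{equation}
If $J=\infty$, this applies with $P_*=\lim P_j$ and $s_J=0$.

\begin{proof}[Proof of Theorem \ref{main}]
The result is local, so let $u$ be $L$-Lipschitz. Only slopes with $|P|\le L$ occur in \eqref{ineq}. Normalize $H(x,0)=0$, and replace $H$ by $\chi(P)H+K\vartheta(P)$. Here $\chi$ is a cutoff equal to $1$ on $B_{L+2}$, the function $\vartheta$ is smooth and convex, vanishes on $B_{L+1}$, is uniformly convex outside $B_{L+2}$ and is quadratic at infinity, and $K$ is large. We may thus assume that $D_P^2H$ is bounded, uniformly positive and uniformly continuous.

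We next add a variable, to keep the slopes away from the minimum of $H$. Let
$$U(x,s)=u(x)+s,\qquad \widetilde H(x,P,\sigma)=H(x,P)+\sigma^2/2.$$
Then $U$ satisfies \eqref{ineq} for $\widetilde H$. Indeed, let $\phi$ touch $U$ from above at $(x_0,s_0)$. Then $\phi_s=1$ and $\phi_{ss}\ge0$ there. Put $b=D_PH(x_0,D_x\phi)$. If $b=0$, then $D^2\phi[(b,1)]=\phi_{ss}\ge0$. Otherwise choose $e$ with $e\cdot b=1$. The function $\phi(x,s_0+e\cdot(x-x_0))-s_0-e\cdot(x-x_0)$ touches $u$ from above, and this gives $D^2\phi[(b,1)]\ge-M$. Lower tests are treated in the same way.

We now work in dimension $n+1$. Take the origin at any point of a fixed compact subset of the domain, and let $H_0$ be $\widetilde H$ frozen at that point. For suitable $\Lambda$ and $\omega$, independent of the point, $H_0\in\mathscr H$ and
\begin{equation}\label{freeze}
U^r\text{ is a $Cr^\beta$-solution for $H_0$, for all small $r$.}
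\end{equation}

Let $\tau>0$. We claim there is $r_1>0$ such that, for all small $r_0$, one can find $r\in[r_1,1]$ and $P_0$, with $|P_0|\le L+1$, satisfying
\begin{equation}\label{first}
|U^{r_0r}(Z)-P_0\cdot Z|\le\tau\qquad\text{in }B_{2\Lambda}.
\end{equation}
Here $r_1$ and the smallness of $r_0$ are uniform with respect to the point, and to $u$. If not, there is a sequence of counterexamples with $r_0,r_1\to0$. By \eqref{freeze}, a subsequence of the functions $U^{r_0}$ converges to a solution of Aronsson's equation for a frozen Hamiltonian. Proposition \ref{linear} provides a fixed $r$ at which the limit satisfies \eqref{first} with $\tau/2$, a contradiction.

Take $\tau=\lambda_0$. Since $U$ is linear in $s$ with slope $1$, the last component of $P_0$ is at least $1/2$. Having fixed $\Lambda$ large beforehand, we get $2\Lambda^{-1}\le|DH_0(P_0)|\le\Lambda/2$, and $U^{r_0r}$ is $(P_0,\lambda_0)$-flat. Fix $r_0$ so small that $Cr_0^\beta\le\epsilon_0\lambda_0$. As $\rho^\beta\le1/2$, \eqref{freeze} gives \eqref{hyp} with $J=\infty$. So \eqref{decay} holds at every point of the compact set, with uniform constants. This proves that $u\in C^{1,\alpha}_{\rm loc}$.
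\end{proof}

\section{Analysis for finite exponents}\label{s6}

In this section $H=N^2/2$, $\beta=1$, and constants depend on $N$. We choose $\Lambda$ large and $\omega$ so that $H\in\mathscr H$. For $2<p<\infty$, an $(N,p)$-harmonic function is a viscosity solution of
\begin{equation}\label{nondiv}
D^2u[DH(Du)]+\frac{N(Du)^2}{p-2}\,D^2H(Du):D^2u=0,
\end{equation}
where the coefficients are set equal to zero at $Du=0$. For $p\ge3$ it therefore satisfies \eqref{delta} with $\delta=C_N/p$.

Let $p\ge2n$ and $\sigma=(n-1)/(p-1)$. The function $(N^\circ)^{1-\sigma}$ is $(N,p)$-harmonic away from the origin. If $|u-u(0)|\le1$ in $B_1$, comparison with its translates gives $|u(Z)-u(Z')|\le C|Z-Z'|^{1-\sigma}$ in $B_{1/2}$. Distinguishing whether or not $|Z-Z'|\ge2^{-1/\sigma}$, we obtain
\begin{equation}\label{almostlip}
|u(Z)-u(Z')|\le C|Z-Z'|+Ce^{-cp}\qquad\text{in }B_{1/2}.
\end{equation}

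The iteration of Section \ref{s5} stops when $\lambda$ is of order $1/p$. At that stage the second term of \eqref{nondiv} survives in the limit, and it provides ellipticity.

\begin{lemma}\label{viscous}
Let $\varepsilon>0$. A bounded continuous viscosity solution of $\F[v]+\varepsilon\Delta_xv=0$ in $Q$ is of class $C^2$.
\end{lemma}

\begin{proof}
We first prove that $v$ is locally Lipschitz in $x$, by the method of Ishii and Lions \cite{IL}. Fix $z_0=(x_0,t_0)$, and let $\omega_v$ be a local modulus of continuity of $v$ in $x$. Near $z_0$, consider
$$v(x,t)-v(y,s)-K\varphi(|x-y|)-\frac{(t-s)^2}\eta-L|(x,t)-z_0|^2,$$
with $\varphi$ increasing and concave. For $L$ fixed and large, $K$ large and $\eta$ small, a positive maximum is interior.

Suppose the maximum stays above a positive number as $\eta\to0$. Then $r=|x-y|$ stays away from zero, and in the limit
$$K\varphi(r)+L|x-x_0|^2\le\omega_v(r).$$
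Let $\nu=(x-y)/r$, $\xi_2=K\varphi'(r)\nu$ and $\xi_1=\xi_2+2L(x-x_0)$. Evaluate the matrix inequality of the theorem of sums on the pair $((\xi_1,1),(\xi_2,1))$. Add $\varepsilon$ times its values on $((\nu,0),(-\nu,0))$ and on $((e_i,0),(e_i,0))$, where $e_i$ is an orthonormal basis of $\nu^\perp\subset\R^d$. The time penalty vanishes on all these pairs, and the equation gives
$$4\varepsilon K|\varphi''(r)|\le C\Big(\frac{K\varphi'(r)}r|x-x_0|^2+K^2\varphi'(r)^2+1\Big).$$
Since $r\varphi'\le\varphi$, letting $\eta\to0$ we find
$$|\varphi''(r)|\le C\big(\varphi'(r)\,\omega_v(r)/r+1\big),$$
with $C$ independent of $K$. Moreover, $r\to0$ as $K\to\infty$. For $\varphi=r^{3/4}$ this is impossible, so $\omega_v(r)\le Cr^{3/4}$. With this bound it is also impossible for $\varphi=r-r^{3/2}$, taken for small $r$. Hence $v$ is locally Lipschitz in $x$.

The coefficients depend only on $D_xv$. We may now truncate them, so that $v$ solves locally a uniformly elliptic equation $A(Dv):D^2v=0$, with $A$ bounded, smooth and Lipschitz. The usual form of the same argument \cite{IL}, in all the variables, shows that $v$ is locally Lipschitz. So $A$ may be taken constant outside a compact set. The Dirichlet problem in a small ball, with boundary values $v$, then has a classical solution \cite[Chapter 15]{GT}. It coincides with $v$ by the strong maximum principle.
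\end{proof}

\begin{lemma}\label{last}
Given $0<c_1<c_2$, there are $p_1$ and $C$ with the following property. Let $p_1\le p<\infty$ and $c_1\le p\lambda\le c_2$. Let $u$ be $(N,p)$-harmonic, a $C_N/p$-solution, and $(P,\lambda)$-flat with $P$ admissible. Then its profile satisfies
$$|Dv(0)|\le C,\qquad |v(z)-Dv(0)\cdot z|\le C|z|^2\quad\text{in }Q.$$
\end{lemma}

\begin{proof}
Take any sequence of such functions with $p_k\to\infty$. It suffices to bound a subsequence of the profiles in $C^2$ near the origin. By Lemma \ref{compact}, we may assume $v_k\to v$ locally uniformly, and also $N(P_k)^2/((p_k-2)\lambda_k)\to\varepsilon>0$.

In the coordinates $(x,t)$, equation \eqref{nondiv} reads $A_k(Dv_k):D^2v_k=0$. Since $H$ is smooth near $P_k$, it follows from \eqref{G} and Taylor's formula that
$$A_k(\xi,a)\longrightarrow(\xi,1)\otimes(\xi,1)+\varepsilon\operatorname{diag}(I_d,0)\qquad\text{in }C^2_{\rm loc}.$$
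The limit matrix is positive definite, and $v$ is $C^2$ by Lemma \ref{viscous}. For a small fixed $s$ and all large $k$, Proposition \ref{savin} thus applies to $v_k(sz)/s-Dv(0)\cdot z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
By translation and scaling, it suffices to prove that, if $u(0)=0$ and $|u|\le1$ in $B_1$, then
\begin{equation}\label{pointwise}
|u(Z)-P_*\cdot Z|\le C|Z|^{1+\alpha_0}\quad\text{in }B_1,\qquad\text{for some }|P_*|\le C.
\end{equation}
We claim there are $r_1>0$ and $p_0$ such that, for $p_0\le p\le\infty$, one can find $r\in[r_1,1/4]$ and $|P_0|\le C$ with
\begin{equation}\label{firstp}
|u(Z)-P_0\cdot Z|\le\frac{\lambda_0}{2\Lambda}\,r\qquad\text{in }B_r.
\end{equation}
Indeed, by the H\"older bound preceding \eqref{almostlip}, a sequence of counterexamples with $p\to\infty$ and $r_1\to0$ has a subsequence that converges uniformly in $B_{1/2}$. The limit enjoys comparison with cones, so it is an absolute minimizer, and Proposition \ref{linear} gives a contradiction. We may assume $\lambda_0\le1$.

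\smallskip\noindent{\it The non-degenerate case $|P_0|>1/4$.} The function $\bar u=u^{r/(2\Lambda)}$ is $(P_0,\lambda_0)$-flat. If $p=\infty$, then \eqref{hyp} holds for $\bar u$ with $J=\infty$, and we apply \eqref{decay}.

If $p<\infty$, let $J$ be the first index with $\epsilon_0\lambda_J<C_N/p$. For $p_0$ large we have $J\ge1$. Then $p\lambda_J$ lies between two positive constants, and $\rho^J\ge p^{-C}$. By \eqref{almostlip}, and after enlarging $p_0$, all the functions $\bar u^{\rho^j}$ with $j\le J$ are $C_N/p$-solutions. So \eqref{hyp} holds, and Lemma \ref{last} applies to $\bar u^{\rho^J}$. It gives $|D\bar u(0)-P_J|\le C\sqrt{\lambda_J}$ and, for $|Z|\le s_J$,
$$|\bar u(Z)-D\bar u(0)\cdot Z|\le C\rho^{-J}|Z|^2\le C\sqrt{\lambda_J}\,\frac{|Z|^2}{s_J}\le C|Z|^{1+\alpha}.$$
Together with \eqref{decay}, for $P_*=D\bar u(0)$, this proves \eqref{pointwise} with the exponent $\alpha$.

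\smallskip\noindent{\it The degenerate case $|P_0|\le1/4$.} Now $|u|\le r/2$ in $B_r$. So $2u^r$ satisfies the same assumptions as $u$, and we start again. After $j$ such steps we reach a radius $R_j\in[r_1^j,4^{-j}]$, with $|u|\le2^{-j}R_j$ in $B_{R_j}$. Choose $\alpha_0\le\alpha$ with $r_1^{\alpha_0}\ge1/2$. Then $2^{-j}\le R_j^{\alpha_0}$, and $|u(Z)|\le C|Z|^{1+\alpha_0}$ for $|Z|\ge R_j$.

If the process never stops, \eqref{pointwise} holds with $P_*=0$. If it stops at step $j$, apply the non-degenerate case to $2^ju^{R_j}$. This gives $|P_*|\le CR_j^{\alpha_0}$, and \eqref{pointwise} in $B_{R_j}$. The two bounds $|P_*|\le CR_j^{\alpha_0}$ and $|u(Z)|\le C|Z|^{1+\alpha_0}$ give \eqref{pointwise} outside that ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conj}]
We follow the scheme of \cite{ATU}, with constants now depending on $N$ and $p$. Solutions of \eqref{poisson} have interior $C^{1,\gamma}$-estimates for some $\gamma>0$ \cite{To}. Since $1+\alpha_0>p'$, Theorem \ref{uniform} and compactness in $C^1_{\rm loc}$ provide $\varrho,\delta_0\in(0,1/2)$ such that
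$$u(0)=0,\quad \|u\|_{L^\infty(B_1)}\le1,\quad\|f\|_\infty\le\delta_0,\quad|Du(0)|\le\delta_0\quad\Longrightarrow\quad\sup_{B_\varrho}|u|\le\varrho^{p'}.$$
By translation and scaling we may assume the first three conditions, and we must show that
\begin{equation}\label{goal}
|u(Z)-Du(0)\cdot Z|\le C|Z|^{p'}.
\end{equation}
The functions $u_j(Z)=\varrho^{-jp'}u(\varrho^jZ)$ solve \eqref{poisson} with sources bounded by $\delta_0$. As long as $|Du_j(0)|\le\delta_0$, we get $|u_{j+1}|\le1$ in $B_1$. If this never stops, then $Du(0)=0$ and \eqref{goal} follows.

Otherwise, let $j$ be the first index with $|Du_j(0)|>\delta_0$. We have $|u_j|\le1$, so $|Du_j(0)|\le C$, that is, $|Du(0)|\le C\varrho^{j(p'-1)}$. This and the bounds on $u_0,\dots,u_j$ give \eqref{goal} for $|Z|\ge\varrho^j$.

By the $C^{1,\gamma}$-estimate, $|Du_j|\ge\delta_0/2$ in a ball of fixed radius. There $u_j$ solves a uniformly elliptic equation with H\"older coefficients and a bounded source, so it has $W^{2,q}$-estimates for every finite $q$. In particular, $|u_j(Z)-Du_j(0)\cdot Z|\le C|Z|^{p'}$ in $B_1$. This is \eqref{goal} for $|Z|\le\varrho^j$, and the proof is complete.
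\end{proof}

\end{document}
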